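# Automorphisms and Morita autoequivalences of Weyl algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Belov-Kanel and Kontsevich: in characteristic zero, the automorphism group of the Weyl algebra $A_n$ is canonically isomorphic to the group of polynomial symplectomorphisms of $\mathbb A^{2n}$. We also prove their arithmetic refinements of this conjecture, and we show that $\operatorname{Pic}A_n(\mathbb C)=\operatorname{Aut}A_n(\mathbb C)$ for every $n$. The proof combines an estimate for plurisubharmonic envelopes, minimal models, and reduced norms in characteristic $p$.

## 1. Introduction

Put $N=2n$ and $z=(x_1,\dots,x_n,y_1,\dots,y_n)$. Let $P_n(R)=R[z]$ carry the standard Poisson bracket, with $\{y_i,x_j\}=\delta_{ij}$. The Weyl algebra $A_n(R)$ has generators $\hat z_i$ and relations $[\hat z_i,\hat z_j]=\{z_i,z_j\}$. Automorphisms are $R$-linear, and those of $P_n(R)$ preserve the bracket. Set $\alpha=\sum x_i\,dy_i$ and $\omega=d\alpha$.

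In characteristic $p$, the algebra $A_n(R)$ is Azumaya of degree $p^n$ over its centre $R[\hat z_1^p,\dots,\hat z_N^p]$. We identify this centre with $R[z_1^p,\dots,z_N^p]$.

### Previous results

Berest and Wilson [BW] determined the orbits of $\operatorname{Aut}A_1$ on ideal classes. Eshmatov [E] extended their equivariant classification of ideals to quantized cyclic Kleinian singularities. His transitivity conjecture was proved in [CEET], and Tikaradze [Ti] treated the Morita classification.

For $A_1$, two facts underlie this theory:

* $\operatorname{Aut}A_1\cong\operatorname{Aut}P_1$ (Dixmier [Di], Makar-Limanov [ML]).
* $\operatorname{Pic}A_1=\operatorname{Aut}A_1$ (Stafford [St]). This is why the orbits classify the domains Morita equivalent to $A_1$.

We prove both facts for all $n$.

Belov-Kanel and Kontsevich [BK] conjectured the first. They proved it for the tame subgroups and proposed a canonical isomorphism defined by reduction modulo $p$; see also Tsuchimoto [Ts]. Kanel-Belov, Elishev and Yu [KEY] have announced proofs of the conjecture over $\mathbb C$, and of independence of the choice of infinite prime, by tame approximation. Later accounts [Ca, Be] still state it as a conjecture. Dodd [Do] deduces $\operatorname{Pic}A_n\cong\operatorname{Aut}P_n$ from a general quantization theorem for Lagrangians, but Kanel-Belov and Fedorov [KF] show that this general theorem needs additional hypotheses. We use neither [KEY] nor [Do].

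### Results

**Theorem A.** *Let $R\supset\mathbb Q$ be a normal domain, for example a field. For each $\Phi\in\operatorname{Aut}A_n(R)$ there is a unique $\varphi\in\operatorname{Aut}P_n(R)$ such that, over some finitely generated subring of $R$,*
$$\Phi(\hat z_i)^p\equiv\varphi(z_i)^p\pmod p\qquad(1\le i\le N)\tag{1}$$
*for all large primes $p$. The map $\Phi\mapsto\varphi$ is a group isomorphism*
$$\beta:\operatorname{Aut}A_n(R)\xrightarrow{\ \sim\ }\operatorname{Aut}P_n(R).$$
*It preserves degrees and is functorial in $R$.*

**Theorem B.** *Every invertible $\mathbb C$-central bimodule over $A_n(\mathbb C)$ comes from an automorphism. Thus*
$$\operatorname{Pic}A_n(\mathbb C)=\operatorname{Aut}A_n(\mathbb C)\cong\operatorname{Aut}P_n(\mathbb C).$$
*Two nonzero finitely generated projective $A_n(\mathbb C)$-modules have isomorphic endomorphism algebras if and only if they lie in the same orbit of this group.*

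Let $k$ be algebraically closed of characteristic $p$. An automorphism $\Phi$ of $A_n(k)$ restricts to the centre $k[z]^p$. This restriction extends uniquely to a ring automorphism $\beta_k(\Phi)$ of $k[z]$.

**Theorem C.** *For all $n,d$ there is $p_0$ such that, for $p>p_0$, the map $\beta_k$ is a bijection $\operatorname{Aut}^{\le d}A_n(k)\to\operatorname{Aut}^{\le d}P_n(k)$. Here $d$ bounds the degrees of an automorphism and of its inverse.*

Theorems A and C prove Conjectures 1, 3 and 4 of [BK]. As noted there, Conjecture 2 follows. To my knowledge, Theorem B was not previously established for any $n\ge2$.

### Method

A symplectomorphism gives a second system of coordinates $\xi$ on $\mathbb A^N$. In characteristic $p$, the reduced norm defines the $\xi$-degree of an element of $A_n$. It suffices to find $N+1$ independent elements of $\xi$-degree at most one.

We pass from the $z$-degree to the $\xi$-degree through a decreasing chain of divisors at infinity. At each step, the Weyl algebra loses no more dimensions than the polynomial ring. The difficulty is that the reduced norm is only guaranteed to define a valuation along *good* divisors, where the Poisson bracket lowers pole orders. Sections 2 and 3 construct a chain for which the other divisors impose no conditions.

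Comparing the Hilbert functions of Morita equivalent algebras goes back to Letzter and Makar-Limanov, and the reduced-norm filtration for $n=1$ appears in [KF]. The Brauer class comparison in Section 5 is from [BK]. Section 2 adapts the Chern–Levine–Nirenberg inequality and Demailly's approximation [De]. Its passage from top forms to forms of degree $N-2$ was suggested by the extension theorems of Kebekus and Schnell [KS].

## 2. Plurisubharmonic weights

In Sections 2–5 we fix $\varphi\in\operatorname{Aut}P_n(\mathbb C)$ and write $\xi_i=\varphi(z_i)$. On $V=\mathbb C^N$ put
$$h_0=\tfrac12\log(2+|z|^2),\qquad h_1=\tfrac12\log(2+|\xi|^2).$$
Choose an integer $M\ge1$ with $M^{-1}h_0\le h_1\le Mh_0$. We abbreviate plurisubharmonic to psh, and set
$$\theta(u)=i\partial\bar\partial u+i\partial u\wedge\bar\partial u,\qquad \mathcal T=\omega^{n-1}\wedge\bar\omega^{n-1}.$$
We also regard $\theta(u)$ as a Hermitian form. The form $\mathcal T$ is closed. Its product with two semipositive $(1,1)$-forms is nonnegative, and for holomorphic $f_1,f_2$,
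$$\mathcal T\wedge i\,df_1\wedge d\bar f_1\wedge i\,df_2\wedge d\bar f_2=c_n|\{f_1,f_2\}|^2\,dV,\qquad c_n>0.$$

We use two classical theorems.

* **Poletsky [Po].** The largest psh minorant of a continuous function $g\ge0$ on $V$ has value $\inf_f\int g\circ f$ at $x$. Here $f$ runs over the maps to $V$ holomorphic near the closed unit disc with $f(0)=x$, and $\int$ is the mean over the circle.
* **Wiener–Masani [WM].** Let $W$ be a measurable positive definite matrix function on the circle, with $W^{\pm1}$ bounded. Then $W=S^*S$ almost everywhere, with $S^{\pm1}$ bounded and holomorphic in the disc. The factor $S$ is unique if $S(0)$ is required to be positive definite.

If $W$ takes values in $\mathrm{Sp}_N(\mathbb C)$, so does the normalized factor $S$. Indeed, let $J$ be the standard symplectic matrix. The involution $S\mapsto J(S^{T})^{-1}J^{-1}$ has fixed group $\mathrm{Sp}_N(\mathbb C)$ and preserves the conditions characterizing $S$.

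Fix $a,b\ge1$ and $0<\eta\le1/\max(a,b)$. Let $\psi=\psi_{a,b}$ be the largest psh minorant of $\min(ah_0,bh_1)$. Then $h_0/M\le\psi\le ah_0$.

**Proposition 2.1.**

1. *There are psh functions $\psi_\delta$ of class $C^{1,1}$, decreasing to $\psi$ as $\delta\downarrow0$, such that almost everywhere*
$$\mathcal T\wedge\theta(\psi_\delta)^2\le Ce^{-2\eta\psi}\,dV,$$
*with $C$ independent of $\delta$.*
2. *For some $C_0>0$, the function $e^{-C_0\psi}$ is Lipschitz.*

*Proof.* For $0<\delta\le1$ put
$$g_0=ah_0+\delta e^{h_0/(4M)},\qquad g_1=bh_1+\delta e^{h_1/2},\qquad g=\min(g_0,g_1).$$
Outside a compact set, $g_0<g_1$. The derivatives of $g_0$ of orders one to three are bounded on $V$. Let $J_0=I$ and let $J_1$ be the Jacobian matrix of $\xi$. Both are symplectic. Direct differentiation gives, uniformly in $\delta$,
$$\theta(g_j)(v)\le Ce^{-h_j}|J_jv|^2\le Ce^{-\eta\psi}|J_jv|^2\qquad(v\in\mathbb C^N).\tag{2}$$

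Let $\psi_\delta$ be the largest psh minorant of $g$. These functions decrease to $\psi$. For $|v|\le1$ we have
$$g(x+v)+g(x-v)-2g(x)\le C_\delta|v|^2.$$
Translating the discs in Poletsky's formula gives the same inequality for $\psi_\delta$. Its real Hessian is therefore bounded above and has nonnegative trace, so it is bounded. Thus $\psi_\delta$ is $C^{1,1}$.

Almost every point $x$ is a point where $\psi_\delta$ is twice differentiable. Fix such an $x$, and choose discs $f_k$ centred at $x$ with $\int g\circ f_k\to\psi_\delta(x)$. At each point of the circle choose $j\in\{0,1\}$, measurably, with $g\circ f_k=g_j\circ f_k$.

Since $g\ge\delta e^{h_0/(4M)}$, the functions $\psi\circ f_k$ are uniformly integrable. Choose $\ell$ with $\int(\eta\psi\circ f_k-\ell)_+\le1$ for all $k$. With $C$ as in (2), factor on the circle
$$|s_k|^2=C\exp\bigl(-\min(\eta\psi\circ f_k,\ell)\bigr),\qquad S_k^*S_k=J_j(f_k)^*J_j(f_k),$$
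where $s_k$ is scalar and $S_k$ is symplectic. The functions $s_k^{\pm1}$ and $S_k^{\pm1}$ are bounded uniformly in $k$, because $j=1$ occurs only over a compact set. The submean inequalities for $\psi\circ f_k$ and $\log\|S_k\|$ give
$$|s_k(0)|^2\le Ce^{1-\eta\psi(x)},\qquad\log\|S_k(0)\|\le C_0\int g\circ f_k,\tag{3}$$
with $C_0$ independent of $x$ and $\delta$.

Put $Y_k=s_k(0)s_k^{-1}S_k^{-1}S_k(0)$. Then $Y_k(0)=I$, so the bounded disc $f_k+Y_kv$ is centred at $x+v$. Hence
$$\psi_\delta(x+v)\le\int g_j(f_k+Y_kv)=\int g\circ f_k+2\operatorname{Re}\lambda_k(v)+\operatorname{Re}B_k(v)+Q_k(v)+O(|v|^3).$$
Here $\lambda_k(v)=\int\partial g_j(Y_kv)$, the form $B_k$ is complex quadratic, and $Q_k(v)$ is the mean of the Levi form of $g_j$ on $Y_kv$. All these terms, including the remainder, are bounded uniformly in $k$. By Cauchy–Schwarz and (2),
$$Q_k(v)+|\lambda_k(v)|^2\le\int|s_k|^2|S_kY_kv|^2=|s_k(0)|^2|S_k(0)v|^2.$$

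Pass to a convergent subsequence and compare with the Taylor expansion of $\psi_\delta$ at $x$. The linear terms agree, and averaging over $v$ and $iv$ removes the complex quadratic terms. By (3) we obtain $A\in\mathrm{Sp}_N(\mathbb C)$ such that, at $x$,
$$\theta(\psi_\delta)(v)\le Ce^{1-\eta\psi(x)}|Av|^2,\qquad\|A\|\le e^{C_0\psi_\delta(x)}.$$
Since $A$ preserves $\mathcal T$ and $dV$, the first assertion follows. The same bounds show that $e^{-C_0\psi_\delta}$ is Lipschitz uniformly in $\delta$, which gives the second. ∎

**Proposition 2.2.** *Let $G,f_1,f_2$ be nonzero polynomials. Let $q\ge1$, $\epsilon>0$ and $0<m'<m$. On $\{f_1f_2\ne0\}$ put*
$$\mu=\left|\frac{\{f_1,f_2\}}{f_1f_2}\right|^2\prod_{j=1}^2\frac{|f_j|^{2\epsilon}}{(1+|f_j|^{2\epsilon})^2}\;dV.$$
*Then*
$$\int|G|^{2/q}e^{-2m\psi}\mu\le C\int|G|^{2/q}e^{-2(m'+\eta)\psi}\,dV.$$

*Proof.* First take smooth data: a psh exhaustion $u$, a function $w>0$ with $\log w$ psh, a closed positive $(N-1,N-1)$-form $\Xi$, and a psh function $\chi$ with $0\le\chi\le\ell$ on $\{u\le r+1\}$. Put $U=e^{u-r-1}$ and $W=w(1-U)_+^3$. On $\{U<1\}$,
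$$i\partial\bar\partial W\ge W\,i\partial\bar\partial\log W\ge-3w\bigl((1-U)^2i\partial\bar\partial U+(1-U)\,i\partial U\wedge\bar\partial U\bigr)\ge-3w\,i\partial\bar\partial U.$$
The last step uses $i\partial U\wedge\bar\partial U\le U\,i\partial\bar\partial U$. The function $W$ is $C^2$ with compact support, so Stokes' theorem gives
$$\int W\,i\partial\bar\partial\chi\wedge\Xi=\int(\chi-\ell)\,i\partial\bar\partial W\wedge\Xi.$$
Consequently
$$\int_{u<r}w\,i\partial\bar\partial\chi\wedge\Xi\le C\ell e^{-r}\int_{u<r+1}w\,i\partial\bar\partial e^u\wedge\Xi.\tag{4}$$

Now let $u\ge\psi_\delta$ be a mollification of $\psi_\delta$. For $0<\tau\le1$ put
$$w=(|G|^2+\tau)^{1/q},\qquad\chi_j=\log\bigl(1+(|f_j|^2+\tau)^\epsilon\bigr).$$
Then $0\le\chi_j\le C\psi\le Cu$. Apply (4) first with $\Xi=\mathcal T\wedge i\partial\bar\partial\chi_2$, and then with $\Xi=\mathcal T\wedge i\partial\bar\partial e^u$. Since $i\partial\bar\partial e^u=e^u\theta(u)$, for $r\ge1$ we get
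$$\int_{u<r}w\,\mathcal T\wedge i\partial\bar\partial\chi_1\wedge i\partial\bar\partial\chi_2\le Cr^2\int_{\psi<r+2}w\,\mathcal T\wedge\theta(u)^2.$$

Let $u\to\psi_\delta$. The forms $\theta(u)$ converge almost everywhere and are locally uniformly bounded. Apply Proposition 2.1, and then let $\delta,\tau\to0$. Fatou's lemma gives
$$\int_{\psi<r}|G|^{2/q}\mu\le Cr^2\int_{\psi<r+2}|G|^{2/q}e^{-2\eta\psi}\,dV.$$
Multiply by $e^{-2mr}$ and sum over the integers $r\ge1$. ∎

**Lemma 2.3.** *For each $\kappa>0$ there are an integer $m>0$ and finitely many polynomials $F_i$ without common zero such that*
$$\Bigl|\tfrac1{2m}\log\sum|F_i|^2-\psi\Bigr|\le\kappa\psi+O(1).$$

*Proof.* By Proposition 2.1, $|\psi-\psi(x)|\le1$ on the ball about $x$ of radius $\rho=ce^{-C_0\psi(x)}\le1$. Consider the Hilbert space of entire functions with $\|F\|^2=\int|F|^2e^{-2m\psi}dV<\infty$. The mean value inequality gives
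$$|F(x)|\le C_me^{(m+NC_0)\psi(x)}\|F\|.$$
So this is a finite-dimensional space of polynomials. Let $(F_i)$ be an orthonormal basis.

Choose $C_1$ with $|z-x|^{2N}(1+|z|^2)^2\le e^{2C_1(\psi(z)+\psi(x))}$, and let $m>C_1$. Let $\chi$ be a standard cutoff on the ball, equal to $1$ on the ball of half the radius. By Hörmander's theorem [H, Theorem 4.4.2], for any psh weight $\gamma$ we can solve $\bar\partial u=\bar\partial\chi$ with
$$\int|u|^2e^{-\gamma}(1+|z|^2)^{-2}dV\le\int|\bar\partial\chi|^2e^{-\gamma}dV.$$
Take $\gamma=2(m-C_1)\psi+2N\log|z-x|$. Then $u(x)=0$. The entire function $F=\chi-u$ satisfies $F(x)=1$ and $\|F\|\le C_me^{-(m-2C_1-C_0)\psi(x)}$. Thus
$$\Bigl|\tfrac12\log\sum|F_i|^2-m\psi\Bigr|\le C\psi+O_m(1),$$
with $C$ independent of $m$. Take $m$ large. ∎

## 3. A chain of divisors at infinity

We use smooth projective compactifications $X$ of $V$, obtained from $\mathbb P^N$ by blowing up at infinity, whose reduced boundary $\Delta$ has simple normal crossings. Such an $X$ has an effective ample divisor with support $\Delta$.

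We require that $[1:z]$ and $[1:\xi]$ both extend to morphisms $X\to\mathbb P^N$. Let $H_0,H_1$ be the pullbacks of the two hyperplanes at infinity, and $E_0,E_1$ their strict transforms. Put $K_X=\operatorname{div}(\omega^n)$. Logarithmic forms pull back to logarithmic forms, so
$$K_X+\Delta\ge-NH_j,\quad\text{with equality along }E_j\qquad(j=0,1).\tag{5}$$

**Definition.** A component $E$ of $\Delta$ is *good* if
$$\operatorname{ord}_E\{f,g\}>\operatorname{ord}_Ef+\operatorname{ord}_Eg$$
for all nonzero polynomials $f,g$. Otherwise it is *bad*.

The inequality extends to rational functions. In local coordinates $t,t_2,\dots,t_N$ at a general point of $E=\{t=0\}$, it says that the coefficients of the Poisson tensor in the frame $t\partial_t,\partial_{t_2},\dots,\partial_{t_N}$ vanish on $E$. The divisors $E_0$ and $E_1$ are good.

Let $L=\sum L_EE$ be supported on $\Delta$. We write $\lambda_L$ for a continuous function on $V$ that equals $-\sum L_E\log|t_E|+O(1)$ near each boundary point, where $t_E$ is a local equation of $E$.

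**Proposition 3.1.** *Let $L$ be a $\mathbb Q$-divisor supported on $\Delta$ with $|\lambda_L-\psi|\le\frac\eta5\psi+O(1)$. Then every bad component lies in the stable base locus of $K_X+\Delta+L$.*

*Proof.* Put $\kappa=\eta/5$. Let $G\ne0$ be a polynomial with $\operatorname{div}G+q(K_X+\Delta+L)\ge0$. In local coordinates on $X$, the measure $|G|^{2/q}e^{-2\lambda_L}dV$ has density $O(\prod|t_E|^{-2})$. Since $\psi\ge h_0/M$, this measure becomes finite after multiplication by $e^{-2\kappa\psi}$. Hence
$$\int|G|^{2/q}e^{-2(1+2\kappa)\psi}dV<\infty.$$
Proposition 2.2, with $m'=1-3\kappa$ and $m=1-2\kappa$, now gives
$$\int|G|^{2/q}e^{-2\lambda_L}\,e^{2\kappa\psi}\mu<\infty.$$

Let $E$ be bad, and choose $f_1,f_2$ with $\operatorname{ord}_E(\{f_1,f_2\}/f_1f_2)\le0$. For small $\epsilon$ we have $e^{2\kappa\psi}\mu\ge c\,dV$ near a general point of $E$. Thus $|G|^{2/q}e^{-2\lambda_L}dV$ is integrable there. Since $|t_E|^{-2}$ is not integrable, $E$ has positive coefficient in $\operatorname{div}G+q(K_X+\Delta+L)$. ∎

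**Proposition 3.2.** *There are a compactification $X$ and $\mathbb Q$-divisors $D_1,\dots,D_{l+1}$ supported on $\Delta$ such that:*

* (a) *$D_1=K_X+\Delta+a_0H_0$ for an integer $a_0>N$, and $D_{l+1}=K_X+\Delta+(N+1)H_1$.*
* (b) *For $i\le l$, we have $\lfloor D_{i+1}\rfloor=\lceil D_i\rceil-\Delta$ and $H^1(X,\lfloor D_{i+1}\rfloor)=0$.*
* (c) *For each $D=D_i$ there is a birational contraction $X\dashrightarrow Y$ to a normal projective variety which contracts every bad component. The pushforward $D_Y$ is $\mathbb Q$-Cartier. On a common resolution, with projections $\pi_X,\pi_Y$,*
$$\pi_X^*D=\pi_Y^*D_Y+F,\tag{6}$$
*where $F\ge0$ contains the strict transform of every bad component.*

*Proof.* For an integer $r>0$ and $0\le j\le r$, put
$$a_j=M(N+1)\,2^{1-j/r},\qquad b_j=(N+1)(2M^2)^{1-j/r},\qquad\psi^{(j)}=\psi_{a_j,b_j}.$$
The value $\eta=1/b_0$ is admissible for all $j$ and does not depend on $r$. We have $\psi^{(0)}=a_0h_0$, $\psi^{(r)}=(N+1)h_1$, and
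$$2^{1/r}\psi^{(j+1)}\le\psi^{(j)}\le(2M^2)^{1/r}\psi^{(j+1)}.$$

For $0<j<r$, approximate $\psi^{(j)}$ by Lemma 2.3. Choose $X$ resolving all the resulting linear systems. Their polar divisors, divided by the respective integers $m$, are nef $\mathbb Q$-divisors $L_j$ with $|\lambda_{L_j}-\psi^{(j)}|\le\kappa\psi^{(j)}+O(1)$. Set $L_0=a_0H_0$ and $L_r=(N+1)H_1$. Interpolate linearly to get $L(s)$ for $0\le s\le r$.

Take $r$ large and then $\kappa$ small. Then every coefficient of $L(s)$ strictly decreases with $s$, and for rational $s$ the divisor $L(s)$ satisfies the hypothesis of Proposition 3.1 with some $\psi^{(j)}$. Each $L(s)$ is nef. It is big because $L(s)\ge(N+1)H_1$.

Let $0=s_1<\dots<s_{l+1}=r$ be the parameters at which some coefficient of $L(s)$ is an integer. They are rational. Put $D_i=K_X+\Delta+L(s_i)$. Then (a) holds, and
$$\lfloor D_{i+1}\rfloor=\lceil D_i\rceil-\Delta=K_X+\lceil L(s_i)\rceil.$$
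Kawamata–Viehweg vanishing gives (b).

For (c), write $D=K_X+\Delta+L$. By (5), $D\ge H_1$, so $D$ is big. Let $A$ be effective and ample with support $\Delta$, and let $\epsilon>0$ be small and rational. In
$$\Delta+L=(\Delta-\epsilon A)+(L+\epsilon A)$$
the last summand is ample. Hence $D\sim_{\mathbb Q}K_X+\Theta$, with $(X,\Theta)$ klt and $\Theta$ big.

By [BCHM, Theorem 1.2], a projective klt pair with $\Theta$ big and $K_X+\Theta$ pseudoeffective has a log terminal model $Y$. For this model $D_Y$ is nef, and (6) holds with $F\ge0$ containing the strict transform of every contracted divisor. The basepoint-free theorem makes $D_Y$ semiample. So a divisor that is not contracted does not lie in the stable base locus of $D$. By Proposition 3.1, all bad components are contracted. ∎

### Reduction modulo $p$

Spread out these finitely many varieties, maps and divisors over a finitely generated ring $R_\varphi\subset\mathbb C$. Include local coordinates at each good component, and a primitive of the closed form $\sum\xi_i\,d\xi_{n+i}-\alpha$.

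After localizing $R_\varphi$, the following holds for every homomorphism $R_\varphi\to k$ to an algebraically closed field of characteristic $p$.

* The variety $X_k$ is smooth. Its boundary has simple normal crossings, and the components of $\Delta$ remain irreducible. We keep their labels "good" and "bad".
* Good components still satisfy the defining inequality.
* Formula (5) and Proposition 3.2 remain true. For the vanishing, use semicontinuity.
* The prime $p$ is odd and as large as we wish compared with the pole orders of $\alpha$ and $\omega$ on $X$.

**Lemma 3.3.** *Let $D=D_i$, let $q\ge1$, and let $0\ne G\in k[z]$. If $\operatorname{div}G+qD$ has nonnegative coefficients along all good components, then it has positive coefficients along all bad components.*

*Proof.* Every prime divisor of $Y_k$ comes from a prime divisor of $X_k$ that is not bad. Thus $\operatorname{div}_YG+qD_Y$ is an effective $\mathbb Q$-Cartier divisor. By (6), $\pi_X^*(\operatorname{div}G+qD)\ge qF$. ∎

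The minimal models make this statement uniform in $q$. This matters because we will take $q=p^n$.

## 4. The Weyl algebra along a good divisor

Fix $R_\varphi\to k$ as above. Put $P=k[z]$, $\mathcal K=k(z)$, $B=A_n(k)$ and $q=p^n$. Let $\operatorname{Nrd}:B\to P^p$ be the reduced norm.

The algebra $\operatorname{Mat}_q(k)$ has generators $u_i,v_i$ $(1\le i\le n)$ and relations
$$[u_i,v_j]=\delta_{ij},\qquad[u_i,u_j]=[v_i,v_j]=0,\qquad u_i^p=v_i^p=0.$$
In $B\otimes\operatorname{Mat}_q(k)$, the elements $x_i=\hat x_i+u_i$ and $y_i=\hat y_i+v_i$ commute. They embed $P$, extending the inclusion of the centre $P^p$.

Define $\nabla_\zeta$, left linear in the vector field $\zeta$, by $\nabla_{\partial/\partial x_i}=-v_i$ and $\nabla_{\partial/\partial y_i}=u_i$. Then
$$[\nabla_\zeta,f]=\zeta(f),\qquad[\nabla_\zeta,\nabla_{\zeta'}]=\nabla_{[\zeta,\zeta']}+\omega(\zeta,\zeta'),\qquad\nabla_\zeta^p=\nabla_{\zeta^p}+c(\zeta),\tag{7}$$
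where
$$c(\zeta)=\zeta^{p-1}(\alpha(\zeta))-\alpha(\zeta^p).$$
The first two relations are checked on coordinate fields. For the third, note that $\nabla^0=\nabla-\alpha$ is flat. Its $p$-curvature is $p$-linear in $\zeta$ and equals $-\alpha(\zeta)^p$ on coordinate fields, hence on all fields. Now apply Jacobson's formula
$$(\nabla^0_\zeta+f)^p=(\nabla_\zeta^0)^p+f^p+\zeta^{p-1}(f)$$
with $f=\alpha(\zeta)$.

For a component $E$, let $\operatorname{gr}_E\mathcal K\cong k(E)[t^{\pm1}]$ be the graded ring of $\operatorname{ord}_E$, and let $\sigma_E$ denote the leading term.

**Proposition 4.1.** *Let $E$ be good. Then $\operatorname{ord}_Eb:=q^{-1}\operatorname{ord}_E\operatorname{Nrd}b$ is a $\mathbb Z$-valued valuation on $B$. There is an embedding of graded $k$-algebras $\operatorname{gr}_EB\hookrightarrow\operatorname{gr}_E\mathcal K$ under which*
$$\sigma_E(b)^q=\sigma_E(\operatorname{Nrd}b).\tag{8}$$

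*Proof.* Complete $\mathcal K$ at $E$ and adjoin $\tau=t^{1/2}$. Call the resulting field $\mathcal F$ and its valuation ring $O$. Let $T_0$ be the $O$-span of $t\partial_t,\partial_{t_2},\dots,\partial_{t_N}$. It consists of the derivations of $\mathcal F$ preserving every $\tau^jO$.

The $\omega$-dual lattice $T_1$ is spanned by the Hamiltonian fields of $\log t,t_2,\dots,t_N$. Since $E$ is good, $T_1\subset\tau^2T_0$, and the Poisson brackets of these Hamiltonians lie in $\tau^2O$. The Hamiltonian field of an element of $\tau^2O$ lies in $\tau^2T_1$. Therefore
$$[\tau^iT_0,\tau^jT_0]\subset\tau^{i+j}T_0,\qquad[\tau^iT_1,\tau^jT_1]\subset\tau^{i+j+2}T_1.\tag{9}$$

Apply the normal form for alternating forms over a discrete valuation ring, before adjoining $\tau$. It gives a basis $e_i$ of $T_0$ with $\omega(e_i,e_{n+i})=\tau^{-2m_i}$ and all other pairings zero. Put $m_{n+i}=m_i$. Then $T_1=\bigoplus O\tau^{2m_i}e_i$, so $m_i\ge1$. The $m_i$ are bounded in terms of the pole order of $\omega$.

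The fields $\zeta_i=\tau^{m_i}e_i$ form a symplectic basis, and $\zeta_i\in\tau^{m_i}T_0\cap\tau^{-m_i}T_1$. Let $T=\bigoplus O\zeta_i$. By (9), with $m=m_i+m_j$, the coefficient of $e_r$ in $[\zeta_i,\zeta_j]$ has $\tau$-order at least
$$\max(m,\;2-m+2m_r)\ge m_r+1.$$
Also $\zeta_i$ raises $\tau$-orders, so $\zeta_i^p\in\tau^pT_0$. As $p$ is large, we conclude that
$$[\zeta_i,\zeta_j]\in\tau T,\qquad\zeta_i^p\in\tau T,\qquad c(\zeta_i)\in\tau O.\tag{10}$$

Put $\mathcal D=(B\otimes\operatorname{Mat}_q(k))\otimes_{P^p}\mathcal F^p$. Let $\Lambda$ be the left $O$-span of the monomials $\nabla_{\zeta_1}^{i_1}\cdots\nabla_{\zeta_N}^{i_N}$ with all $i_j<p$. By (7) and (10), $\Lambda$ is a subring with $\tau\Lambda=\Lambda\tau$ and $\Lambda[\tau^{-1}]=\mathcal D$. Since $\mathcal D$ has dimension $p^N$ over $\mathcal F$, these monomials form a basis.

Filter $\mathcal D$ by the $\tau^j\Lambda$. This filtration is complete. In the graded ring, $\operatorname{gr}\mathcal F$ is central, and the symbols of the $\nabla_{\zeta_i}$ satisfy the relations of $\operatorname{Mat}_q(k)$. Thus
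$$\operatorname{gr}\mathcal D=\operatorname{Mat}_q(\operatorname{gr}\mathcal F).$$
Lift a rank-one idempotent to $e\in\Lambda$. The complete ring $e\mathcal De$ has graded ring $\operatorname{gr}\mathcal F$. So it is a valued division algebra, of dimension $p^N$ over $\mathcal F^p$. It has the same Brauer class and dimension as $B\otimes_{P^p}\mathcal F^p$, so the two algebras are isomorphic.

By Wedderburn's factorization theorem, $\operatorname{Nrd}b$ is a product of $q$ conjugates of $b$. The graded ring is commutative, so conjugates have the same leading term. This gives (8) and identifies the valuation. Its values lie in $\frac12\mathbb Z\cap\frac1q\mathbb Z=\mathbb Z$, so leading terms lie in $\operatorname{gr}_E\mathcal K$. ∎

The argument of the last paragraph also applies to the Bernstein filtration of $\operatorname{Frac}B$. It shows that $-\operatorname{ord}_{E_0}$ is the Bernstein degree and that $\sigma_{E_0}$ is the usual principal symbol.

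## 5. Lifting in characteristic $p$

For an integral divisor $D$ supported on $\Delta$, put
$$B(D)=\{b\in B:\operatorname{ord}_Eb\ge-D_E\text{ for all good }E\}.$$
By Proposition 4.1 this is a vector space. It is finite-dimensional because $E_0$ is good. Write $h^0(D)=\dim H^0(X_k,D)$.

**Lemma 5.1.** *For $i\le l$,*
$$\dim B(\lfloor D_i\rfloor)-\dim B(\lfloor D_{i+1}\rfloor)\le h^0(\lfloor D_i\rfloor)-h^0(\lfloor D_{i+1}\rfloor).$$

*Proof.* Put $D=D_i$ and $\mathcal L=\mathcal O(\lfloor D\rfloor)$. The divisor $Z=\lfloor D_i\rfloor-\lfloor D_{i+1}\rfloor$ is the sum of the components $E$ with $D_E\in\mathbb Z$. By Proposition 3.2(b), the right side of the inequality equals $h^0(Z,\mathcal L|_Z)$.

Let $0\ne b\in B(\lfloor D\rfloor)$. For each good $E\subset Z$, the class of $b$ in degree $-D_E$ of $\operatorname{gr}_E\mathcal K$ is a rational section $s_E$ of $\mathcal L|_E$. For each bad $E\subset Z$, put $s_E=0$. All the $s_E$ depend linearly on $b$.

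View $G=\operatorname{Nrd}b$ as a rational section of $\mathcal L^q$. By Lemma 3.3, its divisor is at least $-q(D-\lfloor D\rfloor)$, and it vanishes on the bad components of $Z$. Together with (8), this gives
$$s_E^q=G|_E\qquad\text{for every component }E\subset Z.$$
The poles of $G|_E$ have order less than $q$, so $s_E$ is regular.

The section $G$ is regular at the generic points of $E\cap E'$ for any two components $E,E'\subset Z$. Hence $s_E^q=s_{E'}^q$ on $E\cap E'$. This intersection is reduced and $q$ is a power of $p$, so $s_E=s_{E'}$ there. Since $Z$ has simple normal crossings, the sections glue.

We obtain a linear map $B(\lfloor D\rfloor)\to H^0(Z,\mathcal L|_Z)$ with kernel $B(\lfloor D_{i+1}\rfloor)$. ∎

**Proposition 5.2.** *For every $R_\varphi\to k$ as above, there is $\Phi\in\operatorname{Aut}B$ with $\Phi(\hat z_i)^p=\xi_i^p$ for all $i$.*

*Proof.* By (5), the spaces $B(D_1)$ and $H^0(X_k,D_1)$ consist of the elements of degree at most $a_0-N$ in $B$ and in $P$ respectively. They have the same dimension. Summing Lemma 5.1 and using $D_{l+1}\ge H_1$, we get
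$$\dim B(D_{l+1})\ge h^0(D_{l+1})\ge N+1.$$

Put $\deg_\xi=-\operatorname{ord}_{E_1}$ and $\sigma=\sigma_{E_1}$. By (5), the elements of $B(D_{l+1})$ have $\deg_\xi\le1$. For any nonzero $b\in B$, the symbol $\sigma(b)$ is a homogeneous rational function of $\xi$ whose $q$-th power is a polynomial. So $\sigma(b)$ is a polynomial, and $\operatorname{gr}_{E_1}B\subset k[\xi]$.

The dimension bound therefore yields elements $X_i\in B$ with $\sigma(X_i)=\xi_i$. By induction on $\deg_\xi$, they generate $B$.

To compute their commutators, let $B'$ be the Weyl algebra on generators $\hat\xi_i$. Identify its centre with $P^p$ by $\hat\xi_i^p=\xi_i^p$. The construction of Section 4, in the coordinates $\xi$, embeds $P$ in $B'\otimes\operatorname{Mat}_q(k)$ and gives operators satisfying the same relations (7). Indeed, $\omega$ is unchanged, and $c(\zeta)$ is unchanged when an exact form is added to $\alpha$.

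The relations (7) imply the defining relations among $\hat x_i,\hat y_i,u_i,v_i$. We thus get a $P^p$-algebra map $B\otimes\operatorname{Mat}_q(k)\to B'\otimes\operatorname{Mat}_q(k)$. Over $\mathcal K^p$ it is an isomorphism, since both sides become central simple of equal dimension. Hence
$$\operatorname{Frac}B\cong\operatorname{Frac}B'\quad\text{over }\mathcal K^p.$$

By (8), this isomorphism identifies $\deg_\xi$ and $\sigma$ with the Bernstein degree and principal symbol of $\operatorname{Frac}B'$. In $\operatorname{Frac}B'$, commutators lower the degree by two and induce the Poisson bracket on symbols. So $[X_i,X_j]-\{\xi_i,\xi_j\}$ has negative degree. It belongs to $B$, so it is zero.

Thus $\hat z_i\mapsto X_i$ defines a surjective endomorphism of the noetherian ring $B$, hence an automorphism. The element $X_i^p-\xi_i^p$ lies in the centre $k[\xi_1^p,\dots,\xi_N^p]$ and has degree less than $p$. So it is a constant $c_i^p$. Set $\Phi(\hat z_i)=X_i-c_i$. ∎

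### Proof of Theorem C

The map $\beta_k$ is a group homomorphism. It preserves degrees, by comparison of principal symbols in $\Phi(\hat z_i)^p=\xi_i^p$. For $p>2$ it sends an affine automorphism to the same affine map. It is therefore injective.

We also use the following fact from [BK, §5.2]. Lifting modulo $p^2$ defines a bracket $p^{-1}[\tilde a,\tilde b]$ on the centre, and this is the standard bracket up to sign. Thus $\beta_k(\Phi)$ is symplectic whenever $\Phi$ lifts to the Witt vectors $W_2(k)$.

Let $\Omega$ be an ultraproduct of algebraically closed fields $k_j$ of positive characteristics, and suppose $\operatorname{char}\Omega=0$. The phrase "almost all $j$" refers to the ultrafilter. A homomorphism from a finitely generated ring to $\Omega$ is represented by homomorphisms to almost all $k_j$.

Any $\Phi\in\operatorname{Aut}A_n(\Omega)$ is defined over a smooth $\mathbb Z$-algebra, so almost all its components $\Phi_j$ lift to $W_2(k_j)$. The maps $\beta_{k_j}$ therefore define an injective, degree-preserving homomorphism
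$$\beta_\Omega:\operatorname{Aut}A_n(\Omega)\to\operatorname{Aut}P_n(\Omega).$$

This map is surjective. Indeed, any $\varphi$ is defined over a finitely generated subring $R\subset\Omega$, which we may embed in $\mathbb C$. Choose $R_\varphi\supset R$. By the Nullstellensatz, $R\to\Omega$ extends to $R_\varphi$. Proposition 5.2 then lifts almost all $\varphi_j$. The lifts and their inverses have bounded degree, so they define a preimage of $\varphi$.

If Theorem C failed for arbitrarily large primes, an ultraproduct of counterexamples would contradict one of the last two paragraphs. ∎

## 6. Independence of the prime

Call an identification of $\mathbb C$ with an ultraproduct as above a *realization*. Each realization $\rho$ gives an isomorphism
$$\beta_\rho:\operatorname{Aut}A_n(\mathbb C)\to\operatorname{Aut}P_n(\mathbb C).$$
We show that it does not depend on $\rho$. A *polynomial family* means the family of specializations of an automorphism over $\mathbb C[t]$.

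**Lemma 6.1.** *The maps $\beta_\rho^{\pm1}$ take polynomial families to polynomial families.*

*Proof.* Let $\Phi\in\operatorname{Aut}A_n(\mathbb C[t])$. All $\mathbb C[t]$-linear derivations of this algebra are inner, so $\partial_t\Phi(\hat z_i)=[H,\Phi(\hat z_i)]$ for some $H$. For almost all $j$, the central element $\Phi_j(\hat z_i)^p$ is therefore killed by $\partial_t$. It is the $p$-th power of a polynomial in $z,t$ of bounded degree. This proves the claim for $\beta_\rho$.

Conversely, a polynomial family $\xi(z,t)$ extends to a symplectomorphism in $n+1$ pairs of variables,
$$(z,t,t')\mapsto(\xi(z,t),\,t,\,t'+H(z,t)),$$
where $H$ satisfies $\partial_t\xi_i+\{H,\xi_i\}=0$. Lift it over $k_j$ by Theorem C. The lift fixes $\hat t$. The images of the $\hat z_i$ commute with $\hat t$ and have degree less than $p$, so they lie in $A_n(k_j)[\hat t]$. The same holds for the inverse. These automorphisms of $A_n(k_j[t])$ define the required family. ∎

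The graph $\Gamma_\varphi=\{(z,\xi(z))\}$ is Lagrangian in $(V\times V,\omega\oplus-\omega)$. A *probe* consists of linear Darboux coordinates $(u,v)\in\mathbb C^N\times\mathbb C^N$ on $V\times V$, together with vectors $a,e\in\mathbb C^N$. Probes form the variety $\mathrm{Sp}_{2N}\times\mathbb A^{2N}$, defined over $\mathbb Q$. We always take them generic over a finitely generated field of definition of the objects involved.

For a generic probe, $u:\Gamma_\varphi\to\mathbb C^N$ is finite. Indeed, the symplectic group acts transitively on the hyperplane at infinity $\mathbb P^{2N-1}$. The parts at infinity of $\Gamma_\varphi$ and of $\{u=0\}$ both have dimension $N-1$, so they are disjoint.

Let $\mathbb K=\bigcup_m\mathbb C((s^{-1/m}))$. The *polar part* of a series is the sum of its terms with positive exponent of $s$. A series is *bounded* if its polar part is zero. Define
$$\mathcal E(\varphi)=\{\text{polar part of }s\,e\cdot v\ :\ (a+se,v)\in\Gamma_\varphi(\mathbb K)\}.$$

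**Lemma 6.2.** *For a generic probe, $\mathcal E(\beta_\rho\Phi)$ depends only on $\Phi$ and the probe.*

*Proof.* Let $\mathcal M$ be $A_n$, regarded as a bimodule with right action twisted by $\Phi$. The probe identifies $A_n\otimes A_n^{\mathrm{op}}$ with the algebra of differential operators in $u$, with $\hat v_i=\partial/\partial u_i$. The module $\mathcal M$ has Gelfand–Kirillov dimension $N$. So it is holonomic, and is a vector bundle with connection on a dense open set.

Restrict it to the line $u=a+se$, and let $\vartheta$ be the action of $s\,d/ds$. By the Levelt–Turrittin theorem, there is a basis over some $\mathbb C((s^{-1/m}))$ in which
$$\vartheta=s\,d/ds+\operatorname{diag}(\varepsilon_i)+\Theta,\qquad\varepsilon_i\in s^{1/m}\mathbb C[s^{1/m}],$$
with $\Theta$ bounded. We claim that $\mathcal E(\beta_\rho\Phi)=\{\varepsilon_i\}$.

Truncating the change of basis far enough preserves this form. So the same form holds over almost all $k_j$. There we can make $\Theta$ block diagonal, with blocks indexed by the distinct $\varepsilon_i$. The usual successive approximation works in characteristic $p$, because it only divides by differences of distinct $\varepsilon_i$, and these have positive degree.

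On a block, write $\vartheta=\varepsilon+\vartheta_0$. For large $p$ we have $(s\,d/ds)^{p-1}\varepsilon=\varepsilon$, so Jacobson's formula gives
$$\vartheta^p-\vartheta=\varepsilon^p+(\vartheta_0^p-\vartheta_0).$$
The last term is linear with bounded matrix. Hence the eigenvalues on this block are $(\varepsilon+\text{bounded})^p$.

On the other hand, $\vartheta^p-\vartheta=s^p(e\cdot\hat v)^p$. By the definition of $\beta_{k_j}$, the support of $\mathcal M_j$ over the centre is the Frobenius image of the graph of $\beta_{k_j}\Phi_j$. So the eigenvalues of $\vartheta^p-\vartheta$ are exactly the elements $(s\,e\cdot v)^p$ with $(a+se,v)$ on that graph.

This proves the claim over almost all $k_j$. To transfer it to $\mathbb C$, let $\chi(\lambda)$ be the characteristic polynomial of $s\,e\cdot v$ for the finite cover of the line. The number of its roots with bounded difference from $\varepsilon_i$ is determined by the Newton polygon of $\chi(\lambda+\varepsilon_i)$. That polygon is the same over $\mathbb C$ and over almost all $k_j$. ∎

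**Lemma 6.3.** *Let $\varphi$ be defined over a finitely generated field $k_0\subset\mathbb C$. If $\mathcal E(\varphi')=\mathcal E(\varphi)$ for a generic probe, then the coefficients of $\varphi'$ are algebraic over $k_0$.*

*Proof.* Let $k_1$ be generated over $k_0$ by these coefficients, and let $\delta$ be a $k_0$-derivation of $k_1$. It suffices to show that $\delta=0$.

Extend $\delta$ to $\mathbb C$ so that it kills the probe, and then to $\mathbb K$ coefficientwise. The points defining $\mathcal E(\varphi)$ are algebraic over the field generated by $k_0$, the probe and $s$. So $\delta$ kills every element of $\mathcal E(\varphi)=\mathcal E(\varphi')$.

Parametrize $\Gamma_{\varphi'}$ as $(u(z),v(z))$. A superscript $\delta$ will mean that $\delta$ is applied to coefficients. Applying $\delta$ to $\sum dv_i\wedge du_i=0$ shows that $v^\delta\cdot du-u^\delta\cdot dv$ is closed. Write this form as $dH$, with $H$ a polynomial.

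Suppose $z(s)\in\mathbb K^N$ satisfies $u(z(s))=a+se$. Then $du(z')=e$ and $du(\delta z)=-u^\delta$. The Lagrangian condition gives
$$\delta\bigl(e\cdot v(z(s))\bigr)=v^\delta\cdot du(z')+dv(\delta z)\cdot du(z')=v^\delta\cdot du(z')-u^\delta\cdot dv(z')=\frac{d}{ds}H(z(s)).$$
Thus $s\frac d{ds}H(z(s))$ is bounded, and so $H(z(s))$ is bounded on every branch.

The coefficients of the characteristic polynomial of $H$ over $\mathbb C[u]$ are therefore constant on the line $a+se$. This line is generic over their field of definition, so they are constants. Hence $H$ is constant.

The equation $dH=0$ says that the vector $(u^\delta,v^\delta)$ is symplectically orthogonal to the graph, and hence tangent to it. In the original coordinates this vector is $(0,\xi'^\delta)$. So $\xi'^\delta=0$, and $\delta$ vanishes on $k_1$. ∎

**Proposition 6.4.** *The map $\beta_\rho$ is independent of $\rho$.*

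*Proof.* Put $\gamma=\beta_{\rho'}\beta_\rho^{-1}$. This is an automorphism of $\operatorname{Aut}P_n(\mathbb C)$ fixing the affine maps. Regard symplectomorphisms as maps of $V$, and write $\varphi^{[t]}(z)=t^{-1}\varphi(tz)$.

Suppose $\varphi(0)=0$. Then $\varphi^{[t]}$ is a polynomial family, and by Lemma 6.1 so is $\gamma(\varphi^{[t]})$. For $t\ne0$ put
$$\chi_t=\bigl(\gamma(\varphi^{[t]})\bigr)^{[1/t]}.$$
By Lemma 6.2, $\mathcal E(\gamma(\varphi^{[t]}))=\mathcal E(\varphi^{[t]})$. Rescaling the graphs and the vectors $a,e$ gives $\mathcal E(\chi_t)=\mathcal E(\varphi)$.

By Lemma 6.3, the coefficients of $\chi_t$ lie in one countable field for all $t\in\mathbb C^\times$. They are Laurent polynomials in $t$, so they are constant. Thus $\chi_t=\chi_1=\gamma(\varphi)$. It follows that $\gamma(\varphi)^{[t]}=\gamma(\varphi^{[t]})$ is polynomial in $t$, which forces $\gamma(\varphi)(0)=0$.

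For arbitrary $\varphi$ and $x\in V$, compose with translations on both sides to move $x$ and $\varphi(x)$ to the origin. We obtain $\gamma(\varphi)(x)=\varphi(x)$. ∎

### Proof of Theorem A

Write $\beta=\beta_\rho$. Composing a realization with a field automorphism of $\mathbb C$ gives another realization. Hence $\beta$ commutes with $\operatorname{Aut}\mathbb C$. It therefore restricts to an isomorphism over every finitely generated subfield of $\mathbb C$.

Let $\Phi$ and $\varphi=\beta(\Phi)$ be defined over a finitely generated ring $R_0\subset\mathbb C$. Suppose that (1) fails at a Zariski dense set of closed points. Choose a sequence $\mathfrak m_j$ of these points such that each nonzero element of $R_0$ lies in only finitely many $\mathfrak m_j$. A nonprincipal ultraproduct of the fields $\overline{R_0/\mathfrak m_j}$ contains $R_0$, is algebraically closed, and has the cardinality of $\mathbb C$. So it is isomorphic to $\mathbb C$ over $R_0$. This realization contradicts Proposition 6.4.

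Thus (1) holds at all closed points of a dense open subset of $\operatorname{Spec}R_0$. For large $p$, the fibre over $p$ is reduced and meets this subset densely. So (1) holds modulo $p$.

Next let $R$ be a normal finitely generated $\mathbb Q$-domain, embedded in $\mathbb C$. Let $\Phi$ and $\varphi$ correspond over $\operatorname{Frac}R$. At a height-one prime with uniformizer $t$, write
$$\Phi(\hat z_i)=t^aU,\qquad\varphi(z_i)=t^bg,$$
where $U$ and $g$ are regular and nonzero modulo $t$. Spread out over a smooth $\mathbb Z$-algebra on which $t=0$ is smooth over $\mathbb Z$ and $U,g$ each have an invertible coefficient.

For large $p$ we have $t^{pa}U^p\equiv t^{pb}g^p\pmod p$. At a generic point of $\{p=t=0\}$, both $U^p$ and $g^p$ are nonzero, because Weyl algebras over fields are domains. Hence $a=b$. Apply this also to the inverse automorphisms. By normality, $\Phi$ is defined over $R$ if and only if $\varphi$ is.

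The congruences (1) determine $\varphi$ uniquely, and they are preserved by ring homomorphisms. This gives functoriality. Finally, every normal domain containing $\mathbb Q$ is a filtered union of normal finitely generated $\mathbb Q$-subalgebras. ∎

## 7. Proof of Theorem B

Let $A=A_n(\mathbb C)$, and let $\mathcal M$ be an invertible bimodule. As a right module it is finitely generated and projective, and its endomorphism ring is a domain. So it has rank one, and we identify it with a right ideal $I\subset A$. We must show that $I$ is principal.

Spread out $\mathcal M$ and its inverse over a smooth $\mathbb Z$-algebra, and fix a realization. For almost all $j$, the invertible bimodule $\mathcal M_j$ induces an automorphism $c\mapsto c'$ of the centre of $A_j=A_n(k_j)$, defined by $cm=mc'$.

*This automorphism preserves the bracket.* Lift $\mathcal M_j$ to $W_2(k_j)$, and choose lifts of $c$ and $c'$. The operator $m\mapsto\tilde cm-m\tilde c'$ is divisible by $p$, so any two such operators commute. Expanding their commutator gives $[\tilde c,\tilde d]m=m[\tilde c',\tilde d']$. Dividing by $p$ gives $\{c,d\}'=\{c',d'\}$.

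*Its degree is bounded independently of $j$.* Fix $0\ne m\in I$, and let $m_i\in I$ be the image of $m$ under the left action of $\hat z_i$. That action is left multiplication by $m_im^{-1}$ in $\operatorname{Frac}A_j$. Hence $(z_i^p)'=(m_im^{-1})^p$ has degree $\deg m_i-\deg m$ in the variables $z^p$. The same argument applies to the inverse bimodule.

Since $\beta_\rho$ is surjective, some $\Phi\in\operatorname{Aut}A$ induces these automorphisms of the centres for almost all $j$. Twist the left action on $\mathcal M$ by $\Phi^{-1}$. This does not change $I$, and the centre now acts in the same way on both sides of $\mathcal M_j$.

As $A_j$ is Azumaya, $\mathcal M_j$ is the tensor product of $A_j$ with an invertible module over its centre. The centre is a polynomial ring, so $\mathcal M_j\cong A_j$. Thus $I_j$ is principal.

By generic freeness, $\operatorname{gr}(I_j)=(\operatorname{gr}I)_j$ for the Bernstein filtration and almost all $j$. These ideals are principal, so $\operatorname{gr}I$ is principal. A lift of its generator generates $I$.

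Hence $\operatorname{Aut}A\to\operatorname{Pic}A$ is surjective. It is injective because the units of $A$ are scalars.

For the last assertion, let $Q,Q'$ be nonzero finitely generated projective right modules. They are generators, since $A$ is simple. An isomorphism $\operatorname{End}Q\cong\operatorname{End}Q'$ gives an invertible bimodule
$$\mathcal M=\operatorname{Hom}_A(Q,A)\otimes_{\operatorname{End}Q}Q'$$
with $Q\otimes_A\mathcal M\cong Q'$. So $Q'$ is a twist of $Q$ by an automorphism. The converse is clear. ∎
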